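# On II₁ factors arising from noncommutative tori: superrigidity up to T-duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ have a normal subgroup $H\simeq\mathbb Z^d$, with $G/H$ acting on $H\otimes\mathbb R$ faithfully, with semisimple Zariski closure and without non-zero bounded orbits. Let $\mu$ be a 2-cocycle on $G$ which is non-degenerate on $H$. We find all the ways of writing an amplification of $L_\mu(H)\subset L_\mu(G)$ as $L_\nu(\Sigma)\subset L_\nu(\Lambda)$, with $\Sigma$ normal in an arbitrary icc group $\Lambda$. They correspond bijectively to invariant Lagrangian sublattices of a unimodular lattice of rank $2d$, that is, to the equivariant $O(d,d|\mathbb Z)$ dualities of the noncommutative torus $L_\mu(H)$. When $G/H$ is hyperbolic, is a rank one lattice or has Haagerup's property, this classifies the factors $L_\mu(G)$ themselves and describes all stable isomorphisms between them. In one family of examples, stable isomorphism is exactly equivalence under the Siegel modular group.

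## 0. Introduction

How much of a 2-cocycle $\mu$ on a group $G$ is remembered by the twisted group algebra $L_\mu(G)$? Nicoara, Popa and Sasyk proved in [NPS] that if $H\subset G$ has the relative property (T), then $L_\mu(G)$ determines $\mu_{|H}$ up to countably many possibilities. Their separability argument does not say what these possibilities are.

Their main examples are the irrational rotation factors $M_\alpha(\Gamma)=L_{\mu_\alpha}(\mathbb Z^2\rtimes\Gamma)$ and the higher dimensional analogues $M_\alpha(\Gamma,n)$. Following a conjecture in [P1], they expected $M_\alpha(\Gamma)$ to remember $\alpha$ in the upper half circle, even stably. For torsion free $\Gamma$, [P2] reduces this to distinguishing actions of $\Gamma$ on the hyperfinite factor up to cocycle conjugacy. In [NPS] these actions are distinguished up to conjugacy, when $\Gamma$ contains a parabolic element. The difficulty with cocycle conjugacy is that the cocycles are merely measurable, so they need not respect the C\*-algebra of the torus or its K-theory.

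In this paper we identify the countable ambiguity, for tori of every dimension and for arbitrary non-degenerate cocycles. We need some terminology.

Call a finite dimensional real representation of a countable group *admissible* if the identity component of the Zariski closure of its image is semisimple and every non-zero vector has an unbounded orbit. A *toral triple* $(G,H,\mu)$ consists of a countable group $G$, a normal subgroup $H\simeq\mathbb Z^d$ with $d\ge1$, and a scalar 2-cocycle $\mu$ on $G$, such that:

- $\Gamma=G/H$ acts faithfully and admissibly on $V=H\otimes\mathbb R$;
- $R=L_\mu(H)$ is a factor.

The extension need not split. The group $G$ is icc, and we write $M=L_\mu(G)$.

Put $e(s)=e^{2\pi is}$ and $W=V^*$, and let $H^*\subset W$ be the dual lattice. The *gauge action* of $W$ on $R$ is $\gamma_y(u_k)=e(\langle y,k\rangle)u_k$. Choose a skew-symmetric $\Theta:V\to W$ with $\operatorname{Ad}u_k=\gamma_{\Theta k}$. The group
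$$\mathcal L=\{y\in W:\gamma_y\text{ is inner}\}=H^*\oplus\Theta H\simeq\mathbb Z^{2d}$$
carries the $\Gamma$-invariant quadratic form $q(m+\Theta k)=\langle m,k\rangle$.

A *Lagrangian lattice* is a direct summand $\Pi\subset\mathcal L$ of rank $d$ which spans $W$ and on which $q$ vanishes. A *polarization* is a $\Gamma$-invariant Lagrangian lattice; $H^*$ is one. We denote by $\Pi^*\subset V$ the dual lattice and put
$$t_\Pi=(\operatorname{covol}\Pi/\operatorname{covol}H^*)^{1/2}.$$

**0.1. Theorem.** *Let $(G,H,\mu)$ be a toral triple.*

*$1^\circ$. Each polarization $\Pi$ gives a toral triple $(G_\Pi,\Pi^*,\mu_\Pi)$ with $G_\Pi/\Pi^*=\Gamma$, and an identification of $L_{\mu_\Pi}(\Pi^*)\subset L_{\mu_\Pi}(G_\Pi)$ with $R^{t_\Pi}\subset M^{t_\Pi}$.*

*$2^\circ$. Let $\Lambda$ be any countable icc group, $\Sigma$ a normal subgroup and $\nu$ a 2-cocycle on $\Lambda$. Let $\phi$ be an isomorphism of $L_\nu(\Sigma)\subset L_\nu(\Lambda)$ onto $R^t\subset M^t$. Then there is a unique polarization $\Pi$ such that $t=t_\Pi$ and, after conjugation by a unitary of $R^t$, $\phi$ takes the canonical unitaries of $\Lambda$ to scalar multiples of those of $G_\Pi$. In particular $(\Lambda,\Sigma,[\nu])\simeq(G_\Pi,\Pi^*,[\mu_\Pi])$.*

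In coordinates, the passage from $H^*$ to $\Pi$ is
$$\Theta\mapsto(A\Theta+B)(C\Theta+D)^{-1},\qquad t_\Pi=|\det(C\Theta+D)|^{1/2},\qquad\begin{pmatrix}A&B\\C&D\end{pmatrix}\in O(d,d|\mathbb Z).$$
This is the duality of Rieffel and Schwarz [RS], known in physics as T-duality. By [Sc] and [Li], it describes the Morita equivalences of smooth tori which carry a compatible connection. See [EL] for smooth Morita equivalence in general. Theorem 0.1 shows that equivariance under $\Gamma$ forces this structure on a measurable equivalence.

To pass from inclusions to factors, let $\mathcal C$ be the class of groups which either have Haagerup's property or are weakly amenable and bi-exact. It contains all hyperbolic groups and all discrete subgroups of rank one simple Lie groups with finite center.

**0.2. Theorem.** *Let $(G,H,\mu)$ be a toral triple and $\phi:L_\nu(\Lambda)\to M^t$ an isomorphism, where $\Lambda$ is icc and has an amenable normal subgroup $\Sigma$ with $\Lambda/\Sigma\in\mathcal C$. Assume either that $(\Lambda,\Sigma,\nu)$ is toral, or that $\Gamma$ and $\Lambda/\Sigma$ have no non-trivial finite normal subgroups. Then $\phi(L_\nu(\Sigma))$ is unitarily conjugate to $R^t$, so that Theorem 0.1 applies.*

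Here is a family where the answer is explicit. Let $J$ be the standard symplectic matrix. Let $\Gamma\subset Sp(2n,\mathbb Z)$ be *strongly irreducible*, in the sense that its finite index subgroups are irreducible on $\mathbb C^{2n}$. For a real symmetric $r\times r$ matrix $X$, the cocycle $e(\frac12x^t(J\otimes X)y)$ on $\mathbb Z^{2n}\otimes\mathbb Z^r$ is $\Gamma$-invariant. It defines an inclusion $R_X\subset M_X(\Gamma)=R_X\rtimes\Gamma$.

Call $X$ *irrational* if $CX+D$ is invertible for every $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in Sp(2r,\mathbb Z)$. This excludes countably many hypersurfaces. For $r=1$ and $X=\theta$ we recover $M_\alpha(\Gamma,n)$, with $\alpha=e(\theta)$.

**0.3. Theorem.** *Let $\Gamma,\Gamma'$ be strongly irreducible and $X,X'$ irrational. Suppose $R_X^t\subset M_X(\Gamma)^t$ is isomorphic to $R_{X'}\subset M_{X'}(\Gamma')$. Then $n=n'$, $r=r'$ and*
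$$\Gamma=h\Gamma'h^{-1},\qquad X'=(AX+B)(CX+D)^{-1},\qquad t=|\det(CX+D)|^n,$$
*where $h$ and $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ are integer matrices which multiply the standard symplectic forms by the same sign.*

*The converse holds if $\Gamma$ fixes a quadratic refinement of $J$ mod 2, which is automatic for $n=1$. If $\Gamma$ or $\Gamma'$ is in $\mathcal C$, the same statements hold for isomorphisms $M_X(\Gamma)^t\simeq M_{X'}(\Gamma')$.*

The smallest case $n=r=1$ shows that the non-isomorphism expected in [NPS] holds and that its stable form fails. For groups outside $\mathcal C$, such as $Sp(2n,\mathbb Z)$ with $n\ge2$, we classify the inclusions, and so distinguish the actions up to cocycle conjugacy. We do not prove that the factor alone determines the inclusion in that case.

Superrigidity theorems for twisted group factors were obtained for wreath products in [DV], following [IPV], and for property (T) lattices in semisimple groups in [OA]. In those results isomorphisms are accounted for by (virtual) isomorphisms of groups. Here there can be infinitely many essentially different presentations, at irrational scales. The bimodules which produce them are Rieffel's Heisenberg modules [R]. Their equivariance under cyclic groups was used for C\*-algebras in [CL], [BCHL] and [CK]. Our contribution is to show that nothing else occurs.

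The main step, in Section 1, is that equivariant embeddings of tori intertwine the gauge actions up to inner automorphisms. The proof is a compactness argument modelled on De Giorgi's improvement of flatness. Section 2 proves Theorem 0.1, by applying this to a comultiplication. Sections 3 and 4 prove Theorems 0.2 and 0.3. The Appendix treats fundamental groups.

## 1. A rigidity property of gauge actions

Admissible representations are completely reducible, and admissibility passes to duals, direct sums and finite index subgroups. Stationary measures below refer to a fully supported probability measure on the group.

**1.1. Lemma.** *Let $V$ be an admissible representation of $\Gamma$, with any norm.*

*$1^\circ$. If the Zariski closure is connected and $F\subset V$ is irreducible, then stationary probability measures on $\mathbb P(F)$ vanish on proper subspaces.*

*$2^\circ$. There is no invariant probability measure on $\mathbb P(V)$.*

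*$3^\circ$. Every vector is a sum of $\dim V+1$ vectors $gv$ with $g\in\Gamma$ and $|v|<1$.*

*Proof.* Part $1^\circ$ is Furstenberg's lemma for strongly irreducible groups (see [BQ], Chapter 4).

For $2^\circ$ we may assume that the Zariski closure is connected. An invariant measure would give one on $\mathbb P(F)$ for some irreducible summand $F$. Take $g_j$ unbounded on $F$, with $g_j/\|g_j\|$ converging there to a singular map $T\neq0$. By $1^\circ$ the measure vanishes on $\ker T$. By invariance it is then carried by the range of $T$, contradicting $1^\circ$.

For $3^\circ$, the set $C=\bigcap_{s>0}\overline{\Gamma\{|v|<s\}}$ is invariant under $\Gamma$ and under scalars. By unboundedness it contains a non-zero vector of each irreducible subrepresentation, so it spans $V$. Write a given vector as a sum of $\dim V$ elements of $C$, approximate each of them, and put the error in the last term. $\square$

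Fix a free ultrafilter $\omega$. For a positive sequence $\varepsilon=(\varepsilon_n)$, we denote by $O(\varepsilon)$ and $o(\varepsilon)$ the groups of sequences $(y_n)$ for which $\lim_\omega|y_n|/\varepsilon_n$ is finite, respectively zero. The next lemma records the direction of high frequencies, an idea familiar from [Bu] and [Oz].

**1.2. Lemma.** *Let $W$ be admissible for $\Gamma$, and let $\gamma^n$ be continuous trace preserving actions of $W$ on a finite von Neumann algebra $(N,\tau)$. Let $Y\subset W^{\mathbb N}$ be $O(\varepsilon)$ or $o(\varepsilon)$, acting on $N^\omega$ by $(\gamma^n_{y_n})_n$, and let $\mathcal D$ be its fixed point algebra.*

*For $g\in\Gamma$ let $\sigma_g=\operatorname{Ad}(w_g)\rho_g$, where $w_g\in\mathcal U(N\cap\mathcal D)$ and $\rho_g$ is a trace preserving automorphism of $N$ with $\rho_g\gamma^n_y=\gamma^n_{gy}\rho_g$. Then:*

*$1^\circ$. $\mathcal K=L^2(N^\omega)\ominus L^2(\mathcal D)$ has no non-zero finite dimensional $\sigma$-invariant subspace.*

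*$2^\circ$. Every positive $\sigma$-invariant $z\in\langle N^\omega,e_{\mathcal D}\rangle$ of finite trace lies in $\mathcal De_{\mathcal D}$.*

*$3^\circ$. If $N$ is a matrix algebra over a twisted group algebra of a lattice, each $\gamma^n$ is its gauge action, and $Y=o(1)$, then $\mathcal D=N$.*

*Proof.* Write $\gamma^n_y=\int_{W^*}e(\langle y,v\rangle)\,dP_n(v)$ on $L^2(N)$. Call a positive sequence $s$ a *scale* if $O(s)\subset Y$. We use two facts.

(a) *For $\xi\in\mathcal K$ and $\eta>0$ there is a scale $s$ with $\|(P_n\{|v|\le1/s_n\})_n\,\xi\|\le\eta$.*

Indeed, $\xi$ is orthogonal to the $Y$-fixed vectors. So some convex combination $T$ of elements of $Y$ satisfies $\|T\xi\|\le\eta/2$. For a large enough scale, $\|T-1\|\le1/2$ on the range of the spectral projection, and $T$ commutes with that projection.

(b) *For any scale $s$, each $a\in\mathcal D$ has a representative $(a_n)$ with $\|a_n\|\le\|a\|$ and $\gamma^n$-spectrum in $\{|v|\le1/s_n\}$.*

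Indeed, for any representative, $\|\gamma^n_{s_ny}(a_n)-a_n\|_2\to0$ along $\omega$, uniformly for bounded $y$. So we may replace $a_n$ by $\int\varphi(y)\gamma^n_{s_ny}(a_n)\,dy$, where $\varphi$ is a probability density with Fourier transform supported in the unit ball.

For $f\in C(\mathbb P(W^*))$, viewed as a function on $W^*$ vanishing at $0$, let $\Phi(f)$ be the compression of $(\int f\,dP_n)_n$ to $\mathcal K$. Then $\Phi$ is positive, and it is unital by (a). We claim that its range commutes with left and right multiplication by $\mathcal D$.

Let $f$ be real and Lipschitz. Put $h(v)=f(v)\min(1,|v|)$ and $h_n=\int h(s_nv)\,dP_n(v)$. Choose a representative of $a\in\mathcal D$ as in (b) for the scale $ms$. Multiplication by $a_n$, on either side, moves the spectrum of $h_n$ by at most $\operatorname{Lip}(h)/m$. By Bernstein's inequality for the group $\operatorname{Ad}e^{ith_n}$, its commutator with $h_n$ has norm at most $\operatorname{Lip}(h)\|a\|/m$. Letting $m\to\infty$, we see that the compression of $(h_n)_n$ to $\mathcal K$ commutes with $a$. By (a), these compressions converge strongly to $\Phi(f)$ as the scale grows. This proves the claim.

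In particular $\operatorname{Ad}w_g$ commutes with $\Phi(f)$, so $\sigma_g\Phi(f)\sigma_g^{-1}=\Phi(f\circ g^{-1})$. If $P$ is the projection onto a subspace as in $1^\circ$, then $f\mapsto\operatorname{tr}(P\Phi(f))$ is a finite invariant measure on $\mathbb P(W^*)$. For $z$ as in $2^\circ$, the same is true of $f\mapsto\operatorname{Tr}(z\Phi(f))$, whose mass is $\operatorname{Tr}(z(1-e_{\mathcal D}))$. Both measures vanish by 1.1.

In $3^\circ$ we have $N\subset\mathcal D$, and the spectral subspaces of bounded sets are finite dimensional. If $\xi\perp L^2(N)$, its spectral mass in each fixed ball therefore tends to zero along $\omega$. The same then holds for some radii tending to infinity. By (b), $\xi\perp\mathcal D$. $\square$

In the next statement $H_1$ is a second lattice, $V_1=H_1\otimes\mathbb R$ and $W_1=V_1^*$.

**1.3. Theorem.** *Let $\Gamma$ act on $H$ and $H_1$, admissibly on $V$ and $V_1$. Let $N=M_m(L_{\mu_1}(H_1))$, with gauge action $\gamma$. Let $p\in N$ be a non-zero projection and $u:H\to\mathcal U(pNp)$ a projective representation. Assume:*

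*(i) For each $g\in\Gamma$ there are $w_g\in\mathcal U(N)$ and a trace preserving automorphism $\rho_g$ with $\rho_g\gamma_y=\gamma_{gy}\rho_g$, such that $\sigma_g=\operatorname{Ad}(w_g)\rho_g$ satisfies $\sigma_g(u_k)\in\mathbb Tu_{gk}$ for all $k$.*

*(ii) Every finite dimensional $\sigma$-invariant subspace of $L^2(u(H)'\cap pNp)$ lies in $\mathbb Cp$.*

*Then there is a $\Gamma$-equivariant linear map $A:W_1\to W$ such that*
$$\lim_{y\to0}\ \sup_{k\in H}\|\gamma_y(u_k)-e(\langle Ay,k\rangle)u_k\|_2=0.$$

*Proof.* Normalize the trace by $\tau(p)=1$, and give $V$ the $\ell^1$-norm of a basis of $H$. For $\varepsilon>0$ and an integer $r\ge1$ put
$$D(\varepsilon,r)=\inf_{A}\ \sup_{|y|\le\varepsilon,\ |k|\le r}\|\gamma_y(u_k)-e(\langle Ay,k\rangle)u_k\|_2,$$
the infimum being over equivariant $A$. Let $\delta=\frac12(\dim V+\dim W_1+1)^{-1}$. Steps 1 to 3 prove the following claim, and Step 4 deduces the theorem.

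*Claim. If $\varepsilon_n\to0$ and $D(\varepsilon_n,r_n)<\delta$, then $\lim_\omega D(\varepsilon_n,r_n)=0$.*

We may assume $\lim_\omega r_n=\infty$, since otherwise $A=0$ works. Choose $A_n$ witnessing $D(\varepsilon_n,r_n)<\delta$. Put
$$Y=O(\varepsilon),\ Y_0=o(\varepsilon)\subset W_1^{\mathbb N},\qquad K=O(r),\ K_0=o(r)\subset H^{\mathbb N}.$$
Rescaled limits $y\mapsto\bar y$ and $k\mapsto\bar k$ identify $Y/Y_0$ with $W_1$ and $K/K_0$ with $V$.

The group $Y$ acts on $N^\omega$ and fixes $N$ pointwise. For $y\in Y$ and $k\in K$ define
$$c(y,k)=\big(e(-\langle A_ny_n,k_n\rangle)\,\gamma_{y_n}(u_{k_n})u_{k_n}^*\big)_n\in\mathcal U(pN^\omega p).$$
With $\beta_k=\operatorname{Ad}u_k$, we have
$$c(y+y',k)=\gamma_y(c(y',k))\,c(y,k),\qquad c(y,k+k')=c(y,k)\,\beta_k(c(y,k')).\tag{1}$$
Since $Y$ fixes each $w_g$, we also have
$$\sigma_g(c(y,k))=c(gy,gk).\tag{2}$$
Hence $\psi(y,k)=\|c(y,k)-p\|_2$ is $\Gamma$-invariant and subadditive in each variable. It is at most $\delta$ when $|\bar y|,|\bar k|<1$.

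*Step 1: $c=p$ on $Y_0\times K$ and on $Y\times K_0$.*

Let $Y'\times K'$ be either of these groups. Decomposing the non-infinitesimal variable by 1.1.$3^\circ$ gives $\psi\le1/2$ on $Y'\times K'$.

Put $\tilde N=N\bar\otimes L(H)$, $\tilde u_k=u_k\otimes\lambda_k$ and $\tilde\sigma_g=\sigma_g\otimes g$. Let $\gamma^n_y=\gamma_y\otimes\hat\gamma_{-A_ny}$, where $\hat\gamma$ is the gauge action on $L(H)$. Let $\mathcal D\subset\tilde N^\omega$ be the fixed point algebra of $Y'$. An element $y\in Y'$ sends $\tilde u_k$ to $(c(y,k)\otimes1)\tilde u_k$. Thus $\|\tilde u_k-E_{\mathcal D}(\tilde u_k)\|_2\le1/2$, and
$$\operatorname{Tr}(\tilde u_ke_{\mathcal D}\tilde u_k^*e_{\mathcal D})=\|E_{\mathcal D}(\tilde u_k)\|_2^2\ge3/4,\qquad k\in K'.$$

Let $z$ be the element of minimal 2-norm in the closed convex hull of the $\tilde u_ke_{\mathcal D}\tilde u_k^*$, $k\in K'$. It is non-zero and positive, and has finite trace. By uniqueness it is $\tilde\sigma$-invariant and commutes with these $\tilde u_k$. By 1.2.$2^\circ$, $z=z_0e_{\mathcal D}$ for a positive $\tilde\sigma$-invariant $z_0\in\mathcal D$, supported on $p\otimes1$.

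Evaluating $\tilde u_kz=z\tilde u_k$ at $\hat1$ gives
$$\tilde u_kz_0=z_0E_{\mathcal D}(\tilde u_k),\qquad k\in K'.\tag{3}$$
Using $-k$ and taking adjoints shows that $z_0\tilde u_k\in\mathcal D$. So (3) implies that $z_0$ commutes with $\tilde u_k$.

Now apply 1.2.$1^\circ$ and 1.2.$3^\circ$ to the gauge action of $W_1\oplus W$ on $\tilde N$. They give $z_0\in\tilde N$. The 2-norms of the Fourier coefficients of $z_0$ in the second leg are constant along the $\Gamma$-orbits in $H$, and all non-zero orbits are infinite. Hence $z_0\in pNp\otimes1$. As $K'$ contains the constant sequences, (ii) shows that $z_0$ is a non-zero multiple of $p\otimes1$. By (3), $\tilde u_k\in\mathcal D$, which is the assertion.

By (1), $c$ now descends to $W_1\times V$. It is $\|\cdot\|_2$-continuous there. Indeed, $\psi(y,k)\to0$ when one variable tends to $0$ and the other stays bounded, since otherwise a diagonal choice of representatives would contradict Step 1. Continuity then follows from (1).

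The values of $c$ therefore generate a von Neumann algebra $\mathcal Q$ with separable predual. By (1) and (2), $\gamma$ and $\beta$ induce continuous actions of $W_1$ and $V$ on $\mathcal Q$, and $\sigma$ induces an action of $\Gamma$. Since $H\subset K_0$, the algebra $\mathcal Q$ commutes with $u(H)$.

Choose $\Gamma_0\subset\Gamma$ of finite index, with connected Zariski closure in $GL(W_1\oplus V)$. Let $E\subset W_1$ and $F\subset V$ be irreducible for $\Gamma_0$.

*Step 2: $c$ is multiplicative in each variable on $E\times F$.*

Consider the closed $\Gamma_0$-invariant set
$$\mathcal X=\{([y],[k])\in\mathbb P(E)\times\mathbb P(F):c(sy,tk)=p\text{ for all }s,t\in\mathbb R\}.$$
A Mautner type argument shows that it is non-empty. There are $g_j\in\Gamma_0$ whose norms tend to infinity on both $E$ and $F$: if one sequence does so only on $E$ and another only on $F$, use their product. Choose unit vectors $y_j\in E$ and $k_j\in F$ with $g_j^{-1}y_j\to0$ and $g_j^{-1}k_j\to0$. By invariance and continuity of $\psi$, every limit point of $([y_j],[k_j])$ lies in $\mathcal X$.

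Let $\mathsf m$ be a stationary probability measure on $\mathcal X$. By 1.1.$1^\circ$ its marginals vanish on proper subspaces. Let $\mathsf s$ be a finite measure on $F^*$ of maximal spectral type for $\beta_{|F}$ on $L^2(\mathcal Q)$. By Fubini's theorem, $\mathsf s(k^\perp\setminus\{0\})=0$ for $\mathsf m$-almost every $([y],[k])$. For such a pair, $\beta_{\mathbb Rk}$ and $\beta_F$ have the same fixed points (compare [PS]). In the same way, $\gamma_{\mathbb Ry}$ and $\gamma_E$ almost surely have the same fixed points. Call a pair in $\mathcal X$ *good* if it has both properties.

If $([y],[k])$ is good and $k'\in F$, then (1) gives
$$c(sy,k')=c(sy,k'+tk)=\beta_{tk}(c(sy,k')).$$
So $c(sy,k')$ is fixed by $\beta_F$. Symmetrically, $c(y',tk)$ is fixed by $\gamma_E$ for all $y'\in E$.

Choose a basis $(y_i)$ of $E$ among the first coordinates of good pairs, and a basis $(k_j)$ of $F$ among the second coordinates. Every $c(sy_i,tk_j)$ is fixed by both $\gamma_E$ and $\beta_F$. By (1), so is every $c(y,k)$ with $y\in E$ and $k\in F$. The identities (1) then say that $c$ is multiplicative in each variable on $E\times F$.

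*Step 3: proof of the Claim.*

Expanding $c(y+y',k+k')$ in two ways shows that the values of $c$ on $E\times F$ commute. Also $c(sy,tk)=c(sty,k)$, first for rational $t$ and then by continuity. So $c$ defines a continuous unitary representation of $E\otimes F$.

The algebra it generates is $L^\infty((E\otimes F)^*,\mathsf p)$, for a probability measure $\mathsf p$. By (2), $\Gamma_0$ acts on it through the linear action, and preserves $\mathsf p$. This action is bounded on the span of the support of $\mathsf p$, since an unbounded sequence would push a set of positive measure to infinity. Hence $L^2(\mathsf p)$ is spanned by finite dimensional $\Gamma_0$-invariant subspaces.

Each of these lies in a finite dimensional $\Gamma$-invariant subspace of $L^2(\mathcal Q)$. By 1.2.$1^\circ$ and 1.2.$3^\circ$, such a subspace lies in $L^2(N)$. By (ii) it lies in $\mathbb Cp$. Thus $c$ is scalar on each $E\times F$, and by (1) on all of $W_1\times V$.

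It follows that $c(y,k)=e(\langle ay,k\rangle)p$ for an equivariant linear $a:W_1\to W$. The maps $A_n+a/(\varepsilon_nr_n)$ then prove the Claim.

*Step 4: conclusion.*

Subadditivity in $k$ gives $D(\varepsilon,r+1)\le2D(\varepsilon,r)$. Fix $0<\eta<\delta/2$. If $\varepsilon$ is small enough, then $D(\varepsilon,1)<\eta$ with $A=0$, and by the Claim no $r$ satisfies $\eta\le D(\varepsilon,r)<\delta$. By induction, $D(\varepsilon,r)<\eta$ for all $r$.

Let $A_r$ witness this. For $k$ in the chosen basis of $H$, we have $|e(\langle A_ry,k\rangle)-1|<2\eta$ on the whole ball $|y|\le\varepsilon$. So the $A_r$ are bounded. A limit point $A$ satisfies
$$\sup_{k\in H}\|\gamma_y(u_k)-e(\langle Ay,k\rangle)u_k\|_2\le\eta,\qquad|y|\le\varepsilon.$$
If $A'$ comes from another value of $\eta$, then for small $y$ the character of $H$ defined by $(A-A')y$ is uniformly within $\delta$ of $1$, hence trivial. So $A=A'$, and the theorem follows. $\square$

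We need a version for amplifications. Let $Q=pM_m(R)p$, where $R=L_\mu(H)$ is a factor, and identify $\operatorname{Out}(Q)$ with $\operatorname{Out}(R)$. Choose unitaries $z_y$ with $z_y\gamma_y(p)z_y^*=p$ and $\|z_y-1\|_2\to0$ as $y\to0$. Put $\gamma^Q_y=\operatorname{Ad}(z_y)\gamma_y|_Q$.

Write $\|T\|_{\infty,2}=\sup_{\|x\|\le1}\|T(x)\|_2$. In this norm, as $y,y'\to0$, different choices of $\gamma_y^Q$ differ by $o(1)$, and so do $\gamma^Q_{y+y'}$ and $\gamma^Q_y\gamma^Q_{y'}$.

An automorphism of $Q$ has *linear part* $g\in GL(H)$ if its class in $\operatorname{Out}(R)$ contains an automorphism sending each $u_k$ into $\mathbb Tu_{gk}$.

**1.4. Corollary.** *Let $\Gamma,H,H_1$ be as in 1.3. Let $Q,Q_1$ be amplifications of factors $L_\mu(H)$, $L_{\mu_1}(H_1)$, and let $\pi:Q\to Q_1$ be a unital embedding. Suppose that for each $g\in\Gamma$ there are automorphisms $\sigma_g$ of $Q$ and $\sigma^1_g$ of $Q_1$, with linear part $g$, such that $\sigma^1_g\pi=\pi\sigma_g$. Suppose also that every finite dimensional $\sigma^1$-invariant subspace of $L^2(\pi(Q)'\cap Q_1)$ lies in $\mathbb C1$.*

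*Then there is an equivariant $A:W_1\to W$ with*
$$\lim_{y\to0}\|\gamma^{Q_1}_y\circ\pi-\pi\circ\gamma^Q_{Ay}\|_{\infty,2}=0.$$
*If $\pi$ is irreducible, these two embeddings are unitarily conjugate for every $y$.*

*Proof.* We may perturb $\sigma_g$ and $\sigma_g^1$ by $\operatorname{Ad}z$ and $\operatorname{Ad}\pi(z)$ without changing the action on the relative commutant. So the hypotheses pass to corners and matrix amplifications of $\pi$. The conclusion does too, since $\gamma_y\to\operatorname{id}$ pointwise. We may therefore assume that $Q=R$ and $\sigma_g(u_k)\in\mathbb Tu_{gk}$. Then 1.3 applies to the unitaries $\pi(u_k)$.

Let $x_y$ be the element of minimal 2-norm in the closed convex hull of the $\gamma_y^{Q_1}(\pi(u_k))\,\pi(\gamma_{Ay}(u_k))^*$. It is a contraction which intertwines the two embeddings, and $\|x_y-1\|_2\to0$. This gives the limit. If $\pi$ is irreducible, $x_y$ is a non-zero multiple of a unitary for small $y$. The $y$ for which the embeddings are conjugate form a subgroup, so they exhaust $W_1$. $\square$

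## 2. Polarizations and dual triples

Let $R=L_\mu(H)$ be a factor. For $\lambda=m+\Theta k\in\mathcal L$ put $\kappa(\lambda)=k$. Thus $\gamma_\lambda=\operatorname{Ad}u_{\kappa(\lambda)}$ and $q(\lambda)=\langle\lambda,\kappa(\lambda)\rangle$. Let $b$ be the polar form of $q$, which is unimodular.

A *frame* on $Q=R^t$ is a continuous ergodic action $\gamma'$ of $W$ whose kernel $\Pi$ is a lattice and which agrees with $\gamma$ in $\operatorname{Out}(Q)=\operatorname{Out}(R)$. Each spectral subspace of a frame is spanned by a unitary $u'_l$, $l\in\Pi^*$. So a frame presents $Q$ as a twisted group algebra of $\Pi^*$, with the same group $\mathcal L$ and with its own maps $\kappa'$ and $q'$.

The next lemma is a von Neumann algebra form of results in [R], [Sc] and [Li]. We give a direct proof.

**2.1. Lemma.** *$1^\circ$. The kernel $\Pi$ of a frame on $R^t$ is a Lagrangian lattice. Moreover $q'=q$ and $t=t_\Pi$.*

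*$2^\circ$. Two frames on $R^t$ with the same kernel are conjugate by an inner automorphism.*

*$3^\circ$. Every Lagrangian lattice is the kernel of a frame.*

*Proof.* $1^\circ$. Let $\mathcal H=M_{1,m}(L^2R)p$ be the $R$–$R^t$ equivalence bimodule. There are unitaries $U_y$ on $\mathcal H$, unique up to scalars, which implement $\gamma_y$ on the left and $\gamma'_y$ on the right. Choose them in a Borel way. They form a projective representation of $W$.

For $\lambda\in\mathcal L$, $U_\lambda$ is a multiple of $\xi\mapsto u_{\kappa(\lambda)}\xi u'^*_{\kappa'(\lambda)}$. Hence
$$U_yU_\lambda U_y^*=e(\langle y,\kappa(\lambda)-\kappa'(\lambda)\rangle)U_\lambda.$$
Since $U_{\lambda/j}$ commutes with $U_\lambda$ for all $j\ge1$, we get $q(\lambda)=q'(\lambda)$. Thus $\Pi=\ker\kappa'$ is a Lagrangian lattice.

We can write $U_y\xi=\gamma_y(\xi)v_y$, with $v_y\in M_m(R)$, $v_yv_y^*=\gamma_y(p)$ and $v_y^*v_y=p$. Let $f\in C_c(W)$ be real, non-zero and of small support, and put $U(f)=\int f(y)U_y\,dy$. Evaluate $U(f)$ on the orthonormal basis $u_ke_i$ of $M_{1,m}(L^2R)$. Parseval's formula gives
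$$\|U(f)\|_{HS}^2=\sum_{k,i}\Big\|\int f(y)e(\langle y,k\rangle)\,e_iv_y\,dy\Big\|^2=t\operatorname{covol}(H^*)\int f^2.\tag{4}$$
The same computation on the other side gives $t^{-1}\operatorname{covol}(\Pi)\int f^2$. So $t=t_\Pi$.

$2^\circ$. Let $\gamma''_y=\operatorname{Ad}(v_y)\gamma'_y$, and put $U_y\xi=v_y\gamma'_y(\xi)$ on $L^2(R^t)$. These operators are scalar for $y\in\Pi$. Their commutator bicharacter therefore defines a homomorphism from the divisible group $W$ to $\Pi^*$, which must vanish.

So the $U_y$ commute with each other and with $U(f)$, which is non-zero and compact by (4). They thus have a common unit eigenvector $\xi$. Then $\xi^*\xi$ is $\gamma'$-invariant, so $\xi$ is a unitary. We obtain $\gamma''_y=\operatorname{Ad}\xi\circ\gamma'_y\circ\operatorname{Ad}\xi^*$.

$3^\circ$. Extend $\kappa_{|\Pi}$ to a linear map $\Omega:W\to V$. It is skew-symmetric because $q_{|\Pi}=0$. Form the central extension of $H\times W$ by $\mathbb T$ in which the $u_k$ multiply according to $\mu$ and
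$$U_yu_kU_y^{-1}=e(\langle y,k\rangle)u_k,\qquad U_yU_{y'}=e(\tfrac12\langle y,\Omega y'\rangle)U_{y+y'}.$$
Take an irreducible unitary representation in which $\mathbb T$ acts by its standard character. Averaging $\operatorname{Ad}U$ over $W/H^*$ gives a faithful normal trace on $u(H)''$ and identifies this algebra with $R$.

For $\lambda\in\mathcal L$, the unitary $z_\lambda=U_\lambda^*u_{\kappa(\lambda)}$ commutes with $R$, and
$$U_yz_\lambda U_y^*=e(\langle y,\kappa(\lambda)-\Omega\lambda\rangle)z_\lambda.$$
For $\lambda\in\Pi$ it is therefore scalar. So $\operatorname{Ad}U$ gives an action of $W/\Pi$ on $R'$, which is ergodic by irreducibility.

For $y\in\Pi$ we have $\langle y,\kappa(\lambda)-\Omega\lambda\rangle=b(y,\lambda)$. Since $b$ is unimodular and $\Pi$ is a direct summand, the $z_\lambda$ provide eigenvectors for all characters of $W/\Pi$. They therefore generate $R'$, and the invariant state is a trace. Hence $(R')^{op}=R^t$ for a finite $t$, and $\operatorname{Ad}U$ is a frame on it with kernel $\Pi$. $\square$

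**2.2. The dual triples.** Let $(G,H,\mu)$ be toral. If $g\in\Gamma$ acts on $R$ by an inner automorphism, then $(g-1)W$ lies in the countable group $\mathcal L$, so $g=1$. Thus $R'\cap M=\mathbb C$, and the normalizer of $R^t$ in $M^t$ is an extension of $\Gamma$ by $\mathcal U(R^t)$. Denote by $g(x)\in\Gamma$ the image of a normalizing unitary $x$.

Given a polarization $\Pi$, fix a frame $\gamma'$ on $R^{t_\Pi}$ with kernel $\Pi$. Let $\tilde G_\Pi$ be the group of normalizing unitaries $x\in M^{t_\Pi}$ such that
$$\operatorname{Ad}x\circ\gamma'_y=\gamma'_{g(x)y}\circ\operatorname{Ad}x,\qquad y\in W.$$

For any normalizing $x$, the action $\operatorname{Ad}x\circ\gamma'_{g(x)^{-1}y}\circ\operatorname{Ad}x^*$ is a frame with kernel $\Pi$. By 2.1.$2^\circ$, $\tilde G_\Pi$ therefore maps onto $\Gamma$. The kernel consists of the unitary eigenvectors of $\gamma'$.

So $G_\Pi=\tilde G_\Pi/\mathbb T$ is an extension of $\Gamma$ by $\Pi^*$. A section $G_\Pi\to\tilde G_\Pi$ is a projective representation, with a cocycle $\mu_\Pi$, and its range is an orthonormal basis of $L^2(M^{t_\Pi})$. This proves 0.1.$1^\circ$.

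*Proof of Theorem 0.1.$2^\circ$.* Write $Q=R^t=L_\nu(\Sigma)$, and let $v_s$, $s\in\Lambda$, be the canonical unitaries. The map $s\mapsto g(v_s)$ identifies $\Lambda/\Sigma$ with $\Gamma$. We will construct a frame whose eigenvectors are the $v_s$, $s\in\Sigma$.

As in [DV], consider the triple comultiplication
$$\Delta:Q\to Q\bar\otimes\overline Q\bar\otimes Q,\qquad\Delta(v_s)=v_s\otimes\bar v_s\otimes v_s,$$
where $\overline Q$ is the conjugate algebra. The target is an amplification of a twisted group factor of $H^3$. Conjugation by $v_s$ and by $v_s\otimes\bar v_s\otimes v_s$, $s\in\Lambda$, gives automorphisms as in 1.4. On the target they permute the basis lines, and since $\Lambda$ is icc, all orbits except that of $\mathbb C1$ are infinite. So 1.4 applies.

Use it for the gauge action of the first leg. As $y\to0$, the distance from $\gamma^Q_y(v_s)\otimes\bar v_s\otimes v_s$ to $\Delta(Q)$ tends to zero, uniformly in $s\in\Sigma$. The projection of this vector onto $L^2(\Delta(Q))$ has norm $|\tau(\gamma^Q_y(v_s)v_s^*)|$. Therefore
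$$\lim_{y\to0}\ \inf_{s\in\Sigma}|\tau(\gamma^Q_y(v_s)v_s^*)|=1.$$

Thus the line $\mathbb C\hat1$ is uniformly almost invariant for the unitary representation $\xi\mapsto\gamma_y^Q(v_s)\xi v_s^*$ of $\Sigma$. We argue as in Lemma 1.1 of [NPS]. The closed convex hull of the conjugates of the projection onto this line contains an invariant Hilbert–Schmidt operator close to that projection. Its top eigenspace is an invariant line close to $\mathbb C\hat1$.

For small $y$ we obtain a character $\chi_y$ of $\Sigma$ and a unit vector $\xi_y$ with
$$\gamma^Q_y(v_s)\xi_y=\chi_y(s)\,\xi_yv_s,\qquad\lim_{y\to0}\|\xi_y-1\|_2=0.$$
Since $\xi_y^*\xi_y$ is central, $\xi_y$ is a unitary. So $\gamma_y^Q=\operatorname{Ad}(\xi_y)\circ\hat\chi_y$, where $\hat\chi_y(v_s)=\chi_y(s)v_s$, and $\|\gamma_y^Q-\hat\chi_y\|_{\infty,2}\to0$.

For small $y,y'$, the characters $\chi_{y+y'}$ and $\chi_y\chi_{y'}$ are uniformly close, hence equal. Also $\chi_y\to1$ pointwise. Consequently $\chi_y(s)=e(\langle y,j(s)\rangle)$ for a homomorphism $j:\Sigma\to V$. Define
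$$\gamma'_y(v_s)=e(\langle y,j(s)\rangle)v_s,\qquad y\in W,\ s\in\Sigma.$$
This action agrees with $\gamma$ in $\operatorname{Out}(Q)$ for small $y$, and so for all $y$.

The map $j$ is proper. Indeed, if $j$ is bounded on a subset of $\Sigma$, then $\gamma_y\to\operatorname{id}$ uniformly on the corresponding $v_s$. These are then uniformly approximated by their Fejér means. They form a precompact orthonormal set, which must be finite.

In particular $\ker j$ is finite, so it is the set of torsion elements of $\Sigma$. It is thus normal in the icc group $\Lambda$, hence trivial. The discrete group $j(\Sigma)$ spans $V$, since otherwise a whole line of $W$ would lie in $\mathcal L$. Therefore $\gamma'$ is a frame, with kernel $\Pi=j(\Sigma)^*$.

For $s\in\Lambda$, conjugation by $v_s$ takes $\gamma'_y$ to $\gamma'_{Ty}$ for some linear $T$. Comparing in $\operatorname{Out}(Q)$ gives $(T-g(v_s))W\subset\mathcal L$, so $T=g(v_s)$. By 2.1, $\Pi$ is a polarization and $t=t_\Pi$. After an inner conjugation, $\gamma'$ is the frame fixed in 2.2. Then $\mathbb Tv(\Lambda)\subset\tilde G_\Pi$. Equality holds because both groups are extensions of $\Gamma$ by $\mathbb Tv(\Sigma)$.

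Finally, two frames with the same eigenvectors differ by a linear map $T$ with $(T-1)W\subset\mathcal L$. They therefore coincide, and $\Pi$ is unique. $\square$

When both sides are toral, this and 2.1.$1^\circ$ give the following invariant.

**2.3. Corollary.** *If $R^t\subset M^t$ is isomorphic to the inclusion of a toral triple $(G_1,H_1,\mu_1)$, then there is a linear isomorphism $T:W_1\to W$ with*
$$T\mathcal L_1=\mathcal L,\qquad q\circ T=q_1,\qquad T\Gamma_1T^{-1}=\Gamma,\qquad t=t_{TH_1^*}.$$

## 3. Conjugacy of the tori and the isomorphism problem

We write $Q\prec P$ for Popa's intertwining relation [P3].

*Proof of Theorem 0.2.* Put $N=M^t=L_\nu(\Lambda)$, $Q=R^t$, $P=L_\nu(\Sigma)$ and $\Gamma_1=\Lambda/\Sigma$.

*Step 1: $Q\prec P$ and $P'\cap N=\mathbb C$.*

By 1.1.$2^\circ$ applied to $W$, the pair $H\subset G$ has the relative property (T). This is Burger's criterion [Bu], whose spectral measure proof does not use a splitting. So $Q\subset N$ is a rigid inclusion in the sense of [P1].

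If $\Gamma_1$ has Haagerup's property, the corresponding multipliers on $N$ converge uniformly on $\mathcal U(Q)$. This gives $Q\prec P$, as in [P1].

Suppose instead that $\Gamma_1$ is weakly amenable and bi-exact. By Theorem 1.4 of [PV], an amenable subalgebra of $N\bar\otimes L(\Gamma_1)$ either intertwines into $N\otimes1$, or has normalizer amenable relative to $N\otimes1$. Apply this to the image of $Q$ under $v_s\mapsto v_s\otimes\lambda_{s\Sigma}$. Since $Q$ is regular, the second alternative would make $\Gamma_1$, and then $N$, amenable. This is impossible, as $\Gamma$ is non-amenable by 1.1.$2^\circ$. The first alternative gives $Q\prec P$.

By Lemma 3.5 of [V], $P'\cap N\prec Q'\cap N=\mathbb C$. So $P'\cap N$ has a finite dimensional direct summand. The sum of its matrix summands of a given size and trace is finite dimensional and invariant under conjugation by $\Lambda$. Since $\Lambda$ is icc, it follows that $P'\cap N=\mathbb C$.

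*Step 2: an irreducible bimodule of finite index.*

Let $w_g$, $g\in\Gamma$, and $w_h$, $h\in\Gamma_1$, be representatives in the normalizers of $Q$ and $P$. Let $\mathsf r_h$ denote right multiplication by $w_h$. For a projection $f\in Q'\cap\langle N,e_P\rangle$, irreducibility of $Q$ gives
$$\sum_{h\in\Gamma_1}\mathsf r_hf\mathsf r_h^*=\operatorname{Tr}(f)1.\tag{5}$$
So non-zero projections have trace at least $1$. By Step 1, $L^2(N)$ therefore contains an irreducible $Q$–$P$ bimodule $\mathcal H$ of finite right dimension.

Let $\tilde{\mathcal H}$ be its isotypic component. Let $S\subset\Gamma\times\Gamma_1$ be the stabilizer of its isomorphism class, and put $K=S\cap\Gamma$ and $K_1=S\cap\Gamma_1$.

By irreducibility of $P$ and $Q$, each of the families $(w_g\mathcal H)_g$ and $(\mathcal Hw_h)_h$ spans $L^2(N)$. So $S$ projects onto both $\Gamma$ and $\Gamma_1$, and $K$, $K_1$ are normal subgroups. Distinct translates of $\tilde{\mathcal H}$ are orthogonal. Summing the squared norms of the projections of $\hat1$ onto all translates gives
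$$\dim{}_Q\tilde{\mathcal H}=|K|,\qquad\dim\tilde{\mathcal H}_P=|K_1|.\tag{6}$$

The group $K_1$ acts projectively on the multiplicity space of $\mathcal H$. This representation is irreducible, since the sum of the $\Gamma_1/K_1$-translates of an invariant operator lies in $Q'\cap N$. It is square integrable by (5). The twisted group algebra of an infinite group has no minimal projections, so $K_1$ is finite.

The automorphisms $\operatorname{Ad}w_g$ of $Q$, $g\in K$, are implemented on $\mathcal H$ by unitaries commuting with $P$. These automorphisms are outer for $g\ne1$, so a cocycle crossed product $Q\rtimes K$ embeds in an amplification of the amenable factor $P$. Hence $K$ is amenable. By the Tits alternative it is virtually solvable. Being normal in a group with semisimple Zariski closure, it is finite. By (6), $\mathcal H$ has finite index.

*Step 3: $K$ and $K_1$ are trivial.*

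This is clear when there are no non-trivial finite normal subgroups. Assume that $(\Lambda,\Sigma,\nu)$ is toral, with gauge action $\gamma^1$ of $W_1$.

Apply 1.4 to the group $S$ and to the irreducible embedding of $Q$ into an amplification of $P$ defined by $\mathcal H$. It shows that $(\gamma_{Ay},\gamma^1_y)$ fixes the class of $\mathcal H$ for every $y\in W_1$. Taking the commutator with $h\in K_1$, we find that $(\operatorname{id},\gamma^1_{hy-y})$ fixes this class too.

Only finitely many elements of $\operatorname{Out}(P)$ fix the class of a finite index bimodule. So $(h-1)W_1$ has finite image in $W_1/\mathcal L_1$, which forces $h=1$. By symmetry $K$ is trivial.

By (6), both dimensions of $\mathcal H$ are now at most $1$. Their product is at least $1$, so both equal $1$. There are thus an isomorphism $\pi:Q\to P$ and a unit vector $\xi\in L^2(N)$ with $x\xi=\xi\pi(x)$ for $x\in Q$. By irreducibility $\xi$ is a unitary, and $\xi P\xi^*=Q$. $\square$

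## 4. Examples

Let $H=\mathbb Z^{2n}\otimes\mathbb Z^r$ carry the cocycle defined by an irrational matrix $X$. If $Xv=m$ for integer vectors $m$ and $v\ne0$, then $(v^t,-m^t)$ is proportional to a row of $(C\ D)$ for some integral symplectic matrix, and $CX+D$ is singular. So no such relation holds, and $R_X$ is a factor. A strongly irreducible subgroup of $Sp(2n,\mathbb Z)$ acts admissibly, so we get a toral triple.

Using $J$, identify $W$ with $\mathbb R^{2n}\otimes\mathbb R^r$. Then
$$H^*=\mathbb Z^{2n}\otimes\mathbb Z^r,\qquad\mathcal L=\mathbb Z^{2n}\otimes(\mathbb Z^r\oplus X\mathbb Z^r),$$
and $b$ is the tensor product of the two standard symplectic forms.

A *quadratic refinement* of $J$ is a map $\epsilon:\mathbb Z^{2n}\to\{\pm1\}$ with $\epsilon(x+y)=\epsilon(x)\epsilon(y)(-1)^{x^tJy}$. The level 2 congruence subgroup fixes all of them. For $n=1$, the refinement $(-1)^{x_1+x_2+x_1x_2}$ is fixed by $SL(2,\mathbb Z)$.

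**4.1. Lemma.** *Let $\Gamma\subset Sp(2n,\mathbb Z)$ be any subgroup fixing a quadratic refinement, and let $X$ be irrational. For $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in Sp(2r,\mathbb Z)$, put $X'=(AX+B)(CX+D)^{-1}$ and $t=|\det(CX+D)|^n$. Then $R_X^t\subset M_X(\Gamma)^t$ is isomorphic to $R_{X'}\subset M_{X'}(\Gamma)$.*

*Proof.* Since $\det(CX+D)$ is a multiplicative cocycle, it suffices to treat the generators $X\mapsto X+B$, with $B$ integral and symmetric, and $X\mapsto-X^{-1}$.

The first multiplies the cocycle by the coboundary of the $\Gamma$-invariant function
$$(x_1,\dots,x_r)\mapsto\prod_i\epsilon(x_i)^{B_{ii}}\prod_{i<j}(-1)^{B_{ij}x_i^tJx_j}.$$

For the second, realize the irreducible Weyl representation of $(\mathbb R^{2n},J)$ in the lattice model. This consists of the locally square integrable functions with
$$f(v+x)=\epsilon(x)e(\tfrac12v^tJx)f(v),\qquad x\in\mathbb Z^{2n}.$$
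There $\Gamma$ is implemented by the genuine unitary representation $f\mapsto f\circ g^{-1}$.

The symplectic space $(V,J\otimes X)$ is equivariantly a sum of $r$ copies of $(\mathbb R^{2n},\pm J)$. So its irreducible Weyl representation $\mathcal W$ also carries a genuine covariant representation of $\Gamma$.

As in the proof of 2.1.$3^\circ$, $\mathcal W(H)''=R_X$, and the commutant is generated by $\mathcal W((1\otimes X^{-1})H)$. The opposite of the commutant is $R_{-X^{-1}}$, with its standard action of $\Gamma$. The frame induced by $\operatorname{Ad}\mathcal W$ has kernel $\Theta H$, so the dimension over $R_X$ is $|\det X|^n$. This equivariant equivalence bimodule gives the required isomorphism of crossed products. $\square$

*Proof of Theorem 0.3.* Take $T$ as in 2.3. On $\mathcal L\otimes\mathbb Q$ the group $\Gamma$ spans $M_{2n}(\mathbb Q)\otimes1$, and similarly for $\Gamma'$. Hence $n=n'$, $r=r'$ and $T=h\otimes T_0$.

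Rescale $h$ to be integral with coprime entries. Then $h\in GL(2n,\mathbb Z)$ and
$$T_0(\mathbb Z^r\oplus X'\mathbb Z^r)=\mathbb Z^r\oplus X\mathbb Z^r.$$
Since $T$ preserves $b$, the maps $h$ and $T_0$ multiply the symplectic forms by the same sign. Write $T_0=D^t+XC^t$ and $T_0X'=B^t+XA^t$. Transposing gives $X'=(AX+B)(CX+D)^{-1}$. Also $t^2=|\det T|=|\det(CX+D)|^{2n}$.

Conversely, conjugation by $h$ identifies the inclusion of $(\Gamma',X')$ with that of $(\Gamma,\pm X')$, according to the sign. Then 4.1 applies. The statement about factors follows from 0.2. $\square$

**4.2. Corollary.** *Let $\Gamma,\Gamma'\subset Sp(2n,\mathbb Z)$ be strongly irreducible and let $\theta,\theta'\in(0,1/2)$ be irrational.*

*$1^\circ$. The inclusions $R_\theta\subset M_\theta(\Gamma)$ and $R_{\theta'}\subset M_{\theta'}(\Gamma')$ are isomorphic if and only if $\theta=\theta'$ and $\Gamma,\Gamma'$ are conjugate in $Sp(2n,\mathbb Z)$. In particular, the actions of $\Gamma$ on the $R_\theta$ are mutually non cocycle conjugate.*

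*$2^\circ$. If $\Gamma\in\mathcal C$, the same classification holds for the factors. Moreover, every automorphism of $M_\theta(\Gamma)$ is an inner perturbation of one which permutes the canonical unitaries up to scalars.*

*Proof.* For $r=1$, the equation $|C\theta+D|=1$ forces $C=0$. Then $\theta'\equiv\pm\theta$ mod 1, and the range of $\theta,\theta'$ forces the sign to be $+$. The polarizations are the $\xi\mathbb Z^{2n}$ with $\xi$ primitive in $\mathbb Z+\theta\mathbb Z$. Only $H^*$ has $t_\Pi=1$, so the last assertion follows from 0.1 and 0.2. $\square$

## Appendix: Fundamental groups

The separability argument of [NPS] shows that the factors considered here have countable fundamental group. The results above give more.

**A.1. Theorem.** *Let $(G,H,\mu)$ be toral, with $\Gamma\in\mathcal C$. Then*
$$\mathcal F(M)=\{t_\Pi:(G_\Pi,\Pi^*,[\mu_\Pi])\simeq(G,H,[\mu])\},$$
*and this is a finitely generated group of algebraic units.*

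*Proof.* The equality follows from 0.1 and 0.2. By 2.3, each $t\in\mathcal F(M)$ satisfies $t^2=|\det T|$ for a linear map $T$ with $T\mathcal L=\mathcal L$. So multiplication by $t^2$ preserves the image of $\bigwedge^d\mathcal L$ in $\bigwedge^dW\simeq\mathbb R$. The multiplier ring of this non-zero finitely generated group is an order in a number field. Dirichlet's unit theorem now applies. $\square$

Suzuki [Su] constructed property (T) factors whose fundamental groups contain prescribed rational numbers, and asked whether irrational numbers can occur. They already occur among the factors of Corollary 2.4.$2^\circ$ in [NPS].

Let $\Gamma$ be an arithmetic lattice in the adjoint group of $Sp(m,1)$, $m\ge2$, which preserves a lattice $\mathbb Z^n$ in the Lie algebra. Embed it in $Sp(2n,\mathbb Z)$ by $g\mapsto g\oplus(g^{-1})^t$. The group $\mathbb Z^{2n}\rtimes\Gamma$ has property (T), and hence so do the factors $M_\theta(\Gamma)$.

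**A.2. Corollary.** *For this $\Gamma$ and irrational $\theta,\theta'$, we have $M_\theta(\Gamma)^t\simeq M_{\theta'}(\Gamma)$ if and only if*
$$t^{1/n}(\mathbb Z+\theta'\mathbb Z)=\mathbb Z+\theta\mathbb Z.$$
*So $\mathcal F(M_\theta(\Gamma))$ is infinite cyclic, with an irrational generator, if $\theta$ is quadratic, and is trivial otherwise.*

*Proof.* The group $\Gamma$ fixes the refinement $(x,y)\mapsto(-1)^{x\cdot y}$. It also commutes with $1\oplus(-1)$, which changes the sign of $J$. Sufficiency thus follows from 4.1.

For necessity, note that $\Gamma\in\mathcal C$, so 0.2 and 2.3 apply. Let $\mathfrak g$ be the rational Lie algebra, which is an absolutely irreducible $\Gamma$-module. The Killing form gives
$$\mathcal L\otimes\mathbb Q=\mathfrak g\otimes\mathbb Q^2\otimes(\mathbb Q+\theta\mathbb Q),$$
with $b$ the tensor product of the Killing form and two area forms.

A polarization therefore spans $\mathfrak g\otimes E$, where $E$ is a plane consisting of tensors of rank at most one. Either $E=\mathbb Q^2\otimes\xi$ or $E=v\otimes(\mathbb Q+\theta\mathbb Q)$. In the second case $\mathfrak g\otimes E$ does not span $W$. So every polarization has the form $\xi\mathbb Z^{2n}$.

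The map $T$ of 2.3 is then $\xi h$ with $h\in GL(2n,\mathbb Z)$. This gives $\xi(\mathbb Z+\theta'\mathbb Z)=\mathbb Z+\theta\mathbb Z$ and $t=|\xi|^n$. $\square$
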